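\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\dd}{\mathrm{d}}
\newcommand{\g}{\mathrm g}
\newcommand{\h}{\mathrm h}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\U}{\mathsf U}
\newcommand{\T}{\mathcal T}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{mainthm}{\sc Theorem}
\newtheorem*{maincor}{\sc Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\title[Neckpinches from positive sectional curvature]{Ricci flow neckpinches from positive sectional curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

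\begin{document}
\begin{abstract}
We construct open sets of metrics with positive sectional curvature on $S^n$, for every $n\geq4$, whose Ricci flow develops a neckpinch. A positively curved sphere can even break into arbitrarily many pieces at the first singular time.
\end{abstract}

\maketitle

\section{Introduction}
Hamilton~\cite{H82} introduced the Ricci flow
\begin{equation*}
\frac{\partial \g}{\partial t}=-2\Ric_\g
\end{equation*}
to prove that a closed $3$-manifold with positive Ricci curvature \emph{shrinks to a round point}: it becomes extinct in finite time and, after rescaling, converges to a space form. The same is true in all dimensions for positive curvature operator, by Hamilton~\cite{H86} and B\"ohm and Wilking~\cite{BW08}, and for strictly $1/4$-pinched curvature, by Brendle and Schoen~\cite{BS}. Each of these theorems rests on a curvature condition that the flow preserves.

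Positive sectional curvature ($\sec>0$), for which such a theorem would be most valuable, is not preserved in general. The first closed examples were homogeneous~\cite{BW07}. Bettiol and Krishnan showed that certain $4$-dimensional metrics of Grove and Ziller~\cite{GZ} immediately lose $\sec\geq0$ \cite{BK19}, and later that $\sec>0$ can be lost on $S^4$ and $\C P^2$ \cite{BK23}; see \cite{DGZ} for further examples. These $4$-dimensional results describe the flow for a short time. They leave open whether the negative curvature is a passing effect, or whether it can grow until the manifold is torn apart. The long-term behavior and singularities of cohomogeneity one flows are among the problems raised in~\cite{BK19}.

Little seems to be known about this. Homogeneous metrics on spheres keep $\sec>0$, by DeVito, Gonz\'alez-\'Alvaro, and Zarei~\cite{DGZ}. They need not become round, as Jensen's Einstein metrics on $S^{4q+3}$ show (see also \cite{Sb}), but their curvature blows up everywhere at once. On $\C P^2$, the Fubini--Study metric is unstable~\cite{Kr}, and there is numerical evidence that nearby flows form a local singularity~\cite{GIKW}. On the other hand, the neckpinches of Angenent and Knopf~\cite{AK} and of Isenberg, Knopf, and \v{S}e\v{s}um~\cite{IKS} start from metrics that are not positively curved.

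Let $\g(t)$, $0\leq t<T$, be a Ricci flow on $S^n$ with singular time $T<\infty$, curvature operator $\Rm$, and scalar curvature $R$. Its \emph{regular set} consists of the points near which the curvature stays bounded as $t\to T$. We say that $\g(t)$ \emph{develops a neckpinch} if:
\begin{enumerate}
\item[(i)] the singularity is of Type I, that is, $|\Rm|\leq C/(T-t)$;
\item[(ii)] whenever $|\Rm|(p_i,t_i)\to\infty$, the manifolds $\big(S^n,R(p_i,t_i)\g(t_i),p_i\big)$ converge smoothly to the round cylinder $S^{n-1}\times\R$;
\item[(iii)] the regular set is nonempty and disconnected.
\end{enumerate}
Our main result is that this happens to positively curved spheres in every dimension not covered by Hamilton's work, and that it happens stably.

\begin{mainthm}
Let $n\geq4$. There is a nonempty $C^\infty$-open set of metrics with $\sec>0$ on $S^n$ whose Ricci flow develops a neckpinch. Moreover, for every $k\geq1$, there is a metric with $\sec>0$ on $S^n$ whose Ricci flow develops a neckpinch with a regular set that has more than $k$ connected components.
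\end{mainthm}

Together with the convergence theorems in dimensions $2$ and $3$ \cite{H88,H82}, this gives:

\begin{maincor}
Ricci flow shrinks every metric with $\sec>0$ on $S^n$, $n\geq2$, to a round point if and only if $n\leq3$. For each $n\geq4$, there is a nonempty open set of metrics with $\sec>0$ on $S^n$ along whose flow the Ricci curvature is not bounded from below.
\end{maincor}

Thus the failure of Ricci flow to round out positively curved spheres cannot be cured by perturbing the initial metric, and $\sec>0$ places no bound on the number of necks at which surgery is needed. For $n=4$, the examples include metrics of cohomogeneity one.

Our spheres are long and thin, with cross-sections that vary slowly along an axis. To leading order, each cross-section evolves by its own Ricci flow, so a neck forms where the \emph{extinction time} of the cross-section has an interior minimum. One might expect $\sec>0$ to forbid this, since it forces the radii of the cross-sections to be concave. However, a Berger $3$-sphere with base of size $b\approx1$ and short Hopf fibers of size $c$ lives for a time close to $\frac18\big(b^2+c^2\log\frac1c\big)$, which is \emph{convex} in $c$. Hence $c$ can be linear and $b^2$ strictly concave along the axis while the extinction time oscillates. This is the effect behind the negative first variation of curvature in~\cite{BK19}, accumulated over the whole life of the cross-section. Positivity of the initial curvature comes from realizing the sphere as a convex hypersurface in a Cheeger deformation~\cite{Ch}.

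To follow the flow up to the singular time without symmetry, we prove that all points of large curvature lie on necks. The argument by first failure is modeled on Perelman's~\cite[Sec.~12]{Pe}. It uses a pinching estimate near the cylinder, in the spirit of those of Hamilton~\cite{H97} and Brendle~\cite{Br}, which we prove directly. Other rigidity and neck propagation results near cylinders have been obtained by Bamler and Lai~\cite{BL}. Our examples are only very weakly pinched, and it would be interesting to know which pinching constants allow a neckpinch.

Section~\ref{sec:prelim} collects what we need about Berger metrics and Ricci flow. The initial metrics are built in Section~\ref{sec:examples}. Their evolution is analyzed in Section~\ref{sec:flow}, which ends with the proofs of the Theorem and the Corollary.

\section{Berger metrics and Ricci flow}\label{sec:prelim}

Throughout, $n\geq4$ and $m=n-1$. All Ricci flows are complete, with bounded curvature on compact time intervals.

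\subsection{Warped Berger metrics}
Let $\sigma_1,\sigma_2,\sigma_3$ be a left-invariant orthonormal coframe of the unit sphere $S^3\subset\C^2$, with $\sigma_1$ dual to the Hopf field. The metrics on a product $U\times S^3$ that are invariant under $\U(2)$ and under complex conjugation are exactly those of the form
\begin{equation}\label{eq:berger}
\g=\g_U+a^2\sigma_1^2+b^2(\sigma_2^2+\sigma_3^2),
\end{equation}
where $a$ and $b$ are positive functions on $U$. For such metrics, the Ricci flow equation yields
\begin{equation}\label{eq:RFab}
(\partial_t-\Delta)\log a=-\frac{2a^2}{b^4},\qquad (\partial_t-\Delta)\log b=-\frac4{b^2}+\frac{2a^2}{b^4},
\end{equation}
where $\Delta$ is the Laplacian of $\g$.

Suppose $U$ is an interval, denote arclength derivatives by primes, and set $Q=a/b$. In the natural orthonormal frame, the curvature operator is block diagonal with respect to the pairs $(e_0\wedge e_1,e_2\wedge e_3)$, $(e_0\wedge e_2,e_3\wedge e_1)$, and $(e_0\wedge e_3,e_1\wedge e_2)$. For a suitable orientation, the first block and the other two blocks are, respectively,
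\begin{equation}\label{eq:blocks}
\begin{bmatrix}-\frac{a''}{a}&-\frac{2Q'}{b}\\[4pt]-\frac{2Q'}{b}&\frac{4-3Q^2-b'^2}{b^2}\end{bmatrix}
\quad\text{and}\quad
\begin{bmatrix}-\frac{b''}{b}&\frac{Q'}{b}\\[4pt]\frac{Q'}{b}&\frac{Q^2}{b^2}-\frac{a'b'}{ab}\end{bmatrix},
\end{equation}
see \cite[Sec.~2]{Ap} and \cite[Sec.~3]{BK23}.

\subsection{Extinction time of Berger spheres}
Given $B,c>0$, let $\T(B,c)$ be the extinction time of the homogeneous metric \eqref{eq:berger} on $S^3$ with
\begin{equation}\label{eq:Bc}
b^2=B,\qquad a^2=\frac{Bc^2}{B+c^2}.
\end{equation}
The whole construction depends on the next fact: some level curve of $\T$ is strictly concave.

\begin{lemma}\label{lem:level}
There are an open interval $J'$ with compact closure in $(0,\infty)$, and a smooth positive function $B_0$ on this closure, such that
\begin{equation*}
\T\big(B_0(c),c\big)=\tfrac18,\qquad B_0''(c)<0,\qquad \tfrac{\partial\T}{\partial B}\big(B_0(c),c\big)>0.
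\end{equation*}
\end{lemma}

\begin{proof}
Let $u=a^2/b^2\in(0,1)$. By \eqref{eq:RFab}, we have $(b^2)_t=4u-8$ and $u_t=8u(1-u)/b^2$. Hence $b^2u/\sqrt{1-u}$ is constant, and $b\to0$ exactly as $u\to1$. Integrating $\dd t=b^2\,\dd u/(8u(1-u))$ from the initial value of $u$ to $1$ gives
\begin{equation*}
\T(B,c)=\frac B8\,\Theta\Big(\frac{c}{\sqrt B}\Big),\qquad \Theta(v)=1+\frac{v^2\operatorname{arsinh}(1/v)}{\sqrt{1+v^2}}.
\end{equation*}
Note that $\Theta>1$, while $\Theta(v)-1=o(v)$ and $\Theta'(v)\to0$ as $v\to0$. The level set $\T=\frac18$ is parametrized by $B=1/\Theta(v)$ and $c=v/\sqrt{\Theta(v)}$. For small $v$, it is therefore the graph of a smooth function $B_0(c)$ with $B_0(c)<1$ and $B_0(c)=1-o(c)$, along which $\partial_B\T=\frac18\big(\Theta-\frac v2\Theta'\big)>0$. Such a function $B_0$ is not convex on any interval $(0,c_1)$. Thus $B_0''<0$ at arbitrarily small values of $c$, and we take $J'$ to be a small neighborhood of one of them.
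\end{proof}

\subsection{General facts about Ricci flow}
Closed manifolds with $\Rm>0$ shrink to round points \cite{H82,H86,BW08}. This convergence is uniform over a compact family of initial metrics, since a single pinching set contains all of their curvature tensors. That is, once the curvature exceeds a large enough constant somewhere, the rescaled metric is as close to round as we wish.

We use freely Shi's existence theorem and derivative estimates, the preservation of $\Rm\geq0$ \cite{Shi1,Shi2}, and Hamilton's compactness theorem \cite{H95}. We also need two standard consequences of Perelman's work. The first lets us control one part of a flow while another part becomes singular.

\begin{lemma}\label{lem:local}
Let $(M_i,\g_i(t))$, $0\leq t<T_i$, and $(M,\g(t))$, $0\leq t\leq t'$, be Ricci flows. Suppose that $\g(0)$ has positive injectivity radius, and that $(M_i,\g_i(0),p_i)$ converges smoothly to $(M,\g(0),p)$. Then, under the same identifications, $\g_i(t)-\g(t)\to0$ in $C^\infty_{\rm loc}(M)$, uniformly for $0\leq t<\min\{t',T_i\}$.
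\end{lemma}

\begin{proof}
We use Lu's form of pseudolocality \cite{Lu}. For each $v>0$ there is $\kappa=\kappa(n,v)>0$ with the following property: if a ball $B(q,r)$ initially has $|\Rm|\leq r^{-2}$ and volume at least $vr^n$, then $|\Rm|(q,t)\leq(\kappa r)^{-2}$ for $t\leq(\kappa r)^2$, as long as the flow exists. There are $r$ and $v$ for which these hypotheses hold, with strict inequalities, at all points and times of $\g(t)$. So the flows $\g_i(t)$ have $|\Rm|\leq(\kappa r)^{-2}$ on any compact subset of $M$, for $i$ large and $t<\min\{(\kappa r)^2,T_i\}$. All derivatives are bounded there too, by Shi's estimates and the smooth convergence of the initial data. Any subsequential limit is a complete flow of bounded curvature starting at $\g(0)$, so it equals $\g(t)$ by the uniqueness theorem of Chen and Zhu~\cite{CZ}. Repeating this finitely many times, with the same time step, proves the lemma.
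\end{proof}

The second is a continuation criterion; compare Cabezas-Rivas and Wilking~\cite{CW}.

\begin{lemma}\label{lem:continue}
Let $\g(t)$, $0\leq t<T<\infty$, be a Ricci flow with $\Rm\geq0$. Suppose there are $D,v>0$ such that every point is within $\g(0)$-distance $D$ of a point whose unit ball has volume at least $v$ at all times. Then the curvature is bounded on $[0,T)$, so the flow extends past $T$.
\end{lemma}

\begin{proof}
Distances do not increase, so every unit ball has volume at least $v(D+1)^{-n}$ at all times, by Bishop--Gromov. For flows with $\Rm\geq0$, such a volume bound implies $R\leq C(1+1/t)$, by \cite[Cor.~11.6]{Pe}.
\end{proof}

\section{On the positively curved examples}\label{sec:examples}

Fix $J'$ and $B_0$ as in Lemma~\ref{lem:level}, and set $\rho=\inf J'>0$.

\subsection{Deformed paraboloids}
Let $\h$ be the metric on $\C^2$ induced by the graph of $|z|^2/(2\rho)$. It has $\sec>0$. Let $\h_c$ be its Cheeger deformation along the Hopf action, that is, the quotient of $(\C^2\times S^1,\h+c^2\dd\theta^2)$ by the diagonal circle action. With $b=|z|$,
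\begin{equation*}
\h_c=\Big(1+\frac{b^2}{\rho^2}\Big)\dd b^2+\frac{b^2c^2}{b^2+c^2}\,\sigma_1^2+b^2(\sigma_2^2+\sigma_3^2).
\end{equation*}

\begin{lemma}\label{lem:parab}
If $c\geq\rho$, then $\h_c$ has $\Rm\geq0$, and $\Hess_{\h_c}|z|^2$ is positive-definite.
\end{lemma}

\begin{proof}
Set $u=1-b'^2=b^2/(b^2+\rho^2)$ and $v=1-Q^2=b^2/(b^2+c^2)$, so that $0\leq v\leq u$. Then
\begin{equation*}
b''=-\frac{u\,b'^2}{b},\qquad Q'=-\frac{vQb'}{b},\qquad a'=Q^3b'.
\end{equation*}
The blocks \eqref{eq:blocks} become
\begin{equation*}
\frac1{b^2}\begin{bmatrix}Q^2b'^2(u+3v)&2vQb'\\2vQb'&u+3v\end{bmatrix}
\quad\text{and}\quad
\frac1{b^2}\begin{bmatrix}u\,b'^2&-vQb'\\-vQb'&u\,Q^2\end{bmatrix},
\end{equation*}
which are positive-semidefinite. The eigenvalues of $\Hess b^2$ are $2b'^4$, $2Q^2b'^2$, $2b'^2$, and $2b'^2$. They are positive, including in the limit $b\to0$.
\end{proof}

\subsection{Cross-sections and caps}
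For $B>0$, $c\geq\rho$, and $\ell>0$, consider the hypersurfaces
\begin{align*}
N(B,c)&=\big\{|z|^2+\ell^{-2}|y|^2=B\big\}\subset\big(\C^2\times\R^{n-4},\ \h_c+|\dd y|^2\big),\\
E(B,c)&=\big\{|z|^2+\ell^{-2}|y|^2+e^x=B\big\}\subset\big(\C^2\times\R^{n-4}\times\R,\ \h_c+|\dd y|^2+\dd x^2\big).
\end{align*}
By Lemma~\ref{lem:parab} and the Gauss equation, both have $\Rm>0$. The \emph{cross-section} $N(B,c)$ is diffeomorphic to $S^m$, and we write $\tau_\ell(B,c)$ for its extinction time. The \emph{cap} $E(B,c)$ is complete, and smoothly asymptotic to $N(B,c)\times\R$ as $x\to-\infty$. If $n=4$, then $N(B,c)$ is the Berger sphere \eqref{eq:Bc} and $\ell$ plays no role.

\begin{proposition}\label{prop:times}
The following hold:
\begin{enumerate}
\item[(a)] $\tau_\ell(B,c)\to\T(B,c)$ as $\ell\to\infty$, uniformly for $(B,c)$ in compact sets;
\item[(b)] the Ricci flow of $E(B,c)$ exists on $[0,\tau_\ell(B,c))$.
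\end{enumerate}
\end{proposition}

\begin{proof}
In (a), we may assume $n\geq5$. The metric on $N(B,c)$ is invariant under $\U(2)$ and complex conjugation, hence so is its flow. On the set $\{z\neq0\}$, the flow therefore has the form \eqref{eq:berger}, with functions $a$ and $b$ that tend to zero at $\{z=0\}$. Let $(\bar a(t),\bar b(t))$ be the homogeneous solution of \eqref{eq:RFab} starting at \eqref{eq:Bc}. Initially $a\leq\bar a$ and $b\leq\bar b$. The right-hand side of the first equation in \eqref{eq:RFab} increases with $b$, and that of the second increases with $a$. So the maximum principle preserves these two inequalities. Since $\bar b(t)\to0$ as $t\to\T(B,c)$, we obtain $\tau_\ell\leq\T$.

Now suppose that $\ell_i\to\infty$, $(B_i,c_i)\to(B,c)$, and $\tau_{\ell_i}(B_i,c_i)\leq t'<\T(B,c)$. Based at points with $y=0$, the cross-sections converge to the product of the Berger sphere \eqref{eq:Bc} with $\R^{n-4}$. For a fixed large $i$, Lemma~\ref{lem:local} bounds the volume of the unit ball at the base point from below, up to the extinction time. This contradicts Lemma~\ref{lem:continue}, and proves (a).

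For (b), suppose that the maximal flow of $E(B,c)$ ends before $\tau_\ell(B,c)$. Apply Lemma~\ref{lem:local} to this flow along any divergent sequence of base points, with limit $N(B,c)\times\R$. It follows that unit balls centered outside some compact set have volume bounded below at all times. This again contradicts Lemma~\ref{lem:continue}.
\end{proof}

\subsection{The metrics}
Fix $k\geq1$, an interval $J=[c_-,c_+]\subset J'$, and disjoint closed intervals $I_1,\dots,I_k\subset(c_-,c_+)$. Choose smooth functions $\chi_j\geq0$ supported in $I_j$, with $\max\chi_j=1$. For $s$ in the simplex $\Pi=\{s\in[0,1]^k:\sum_js_j=1\}$, set
\begin{equation*}
B_s=B_0-\alpha\sum_js_j\chi_j.
\end{equation*}
We take $\alpha>0$ so small that $B_s>0$ and $B_s''<0$ on $J'$ for all $s$, and that $\partial_B\T(B,c)>0$ whenever $B_0(c)-\alpha\leq B\leq B_0(c)$. Each $s\in\Pi$ has a coordinate $s_j\geq1/k$. Hence there is $\delta>0$ such that $\min_{c\in J}\T(B_s(c),c)\leq\frac18-4\delta$ for all $s$.

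By Proposition~\ref{prop:times}(a), we can fix $\ell$ so that $|\tau_\ell-\T|<\delta$ at all pairs $(B_s(c),c)$ and $(B_0(c),c)$ with $c\in J$. Writing $\tau=\tau_\ell$ and $t_*=\frac18-2\delta$, we have:
\begin{align}
&\tau(B_0(c),c)>t_*\ \text{ for all }c\in J;\label{eq:long}\\
&\text{for each }s\in\Pi,\text{ there is }c\in J\text{ with }\tau(B_s(c),c)<t_*.\label{eq:short}
\end{align}

Given $\lambda>0$, endow $X_\lambda=\C^2\times\R^{n-4}\times\lambda J'$ with the metric $\h_{x/\lambda}+|\dd y|^2+\dd x^2$. This is the quotient, by a free isometric circle action, of the product of $(\C^2,\h)$, $\R^{n-4}$, and the flat surface $\big(\lambda J'\times S^1,\ \dd x^2+(x/\lambda)^2\dd\theta^2\big)$. By O'Neill's formula, $X_\lambda$ has $\sec\geq0$. Define
\begin{equation*}
F=|z|^2+\ell^{-2}|y|^2+f(x),\qquad f(x)=-B_s(x/\lambda)+e^{\lambda c_--x}+e^{x-\lambda c_+},
\end{equation*}
and let $\g_{\lambda,s}$ be the metric induced on $\{F=0\}\subset X_\lambda$.

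Both exponentials are bounded on $\{F\leq0\}$, uniformly in $\lambda$ and $s$. So on this set $x$ stays within bounded distance of $\lambda J$. Since $f''>0$, for large $\lambda$ the set $\{F\leq0\}$ is a compact smooth convex body in the Euclidean coordinates $(z,y,x)$. Radial projection from $\big(0,0,\lambda(c_-+c_+)/2\big)$ identifies its boundary with $S^n$, smoothly in $s$.

We call the manifolds $N(B_s(c),c)\times\R$, with $s\in\Pi$ and $c\in J$, and the two caps $E(B_0(c_\pm),c_\pm)$ the \emph{models}.

\begin{proposition}\label{prop:metrics}
The metrics $\g_{\lambda,s}$ have the following properties:
\begin{enumerate}
\item[(a)] for $\lambda$ large, $\g_{\lambda,s}$ has $\sec>0$ for all $s\in\Pi$;
\item[(b)] if $\lambda_i\to\infty$, $s_i\to s$, and $x(p_i)/\lambda_i\to c$, then a subsequence of $(S^n,\g_{\lambda_i,s_i},p_i)$ converges smoothly to a model. This model is $N(B_s(c),c)\times\R$, or else $c=c_\pm$ and it is the corresponding cap.
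\end{enumerate}
\end{proposition}

\begin{proof}
In $\h_c$, only the coefficient $a^2$ of $\sigma_1^2$ depends on $c=x/\lambda$. Hence, on $X_\lambda$,
\begin{equation*}
\Hess F=\Hess_{\h_c}|z|^2+2\ell^{-2}|\dd y|^2+f''\,\dd x^2+f'\,\frac{\partial_xa}{a}\,a^2\sigma_1^2.
\end{equation*}
On $\{F=0\}$, the quantities $|z|$ and $|f'|$ are uniformly bounded, and $0\leq\partial_xa/a\leq1/x\leq1/(\lambda\rho)$. By Lemma~\ref{lem:parab}, the first term dominates the last when $\lambda$ is large. Thus $\Hess F>0$, and (a) follows from the Gauss equation.

For (b), translate $x$ by $x(p_i)$. The ambient metrics converge smoothly on compact sets to $\h_c+|\dd y|^2+\dd x^2$. If $x(p_i)$ moves away from both $\lambda_ic_-$ and $\lambda_ic_+$, then $F$ converges to $|z|^2+\ell^{-2}|y|^2-B_s(c)$. Otherwise, along a subsequence, exactly one exponential survives in the limit, and $B_s(c_\pm)=B_0(c_\pm)$. In both cases, $0$ is a regular value of the limit function.
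\end{proof}

\section{Evolution under Ricci flow}\label{sec:flow}

We first study arbitrary flows on $S^n$ whose regions of large curvature consist of necks. We then show that the flows of $\g_{\lambda,s}$, and of all nearby metrics, are of this kind.

\subsection{Necks}
A point $p$ of $(M^n,\g)$ is an \emph{$\eps$-neck point} if $R(p)>0$ and there is an embedding of $S^m\times(-1/\eps,1/\eps)$ in $M$ with two properties. It pulls back $R(p)\g$ to a metric that is $\eps$-close in $C^{\lfloor1/\eps\rfloor}$ to the round cylinder of scalar curvature $1$. And $p$ lies on the \emph{central sphere}, which is the image of $S^m\times\{0\}$.

The shrinking cylinder satisfies $\partial_tR=2R^2/m$. Hence, at any $4\eps$-neck point of a Ricci flow,
\begin{equation}\label{eq:neck}
|\Rm|\leq CR,\qquad \big|\nabla R^{-1/2}\big|\leq\eta,\qquad \tfrac1m\leq-\partial_tR^{-1}\leq\tfrac3m,
\end{equation}
where $\eta\to0$ as $\eps\to0$. From now on, $\eps>0$ is fixed, and small enough in terms of $n$ for the proofs in this subsection.

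\begin{lemma}\label{lem:pinch}
Let $\g(t)$, $t<0$, be an ancient Ricci flow in which every point is a $4\eps$-neck point at every time. Then $\Ric\geq0$. Wherever $\Ric$ has a kernel, the curvature tensor is that of a round cylinder.
\end{lemma}

\begin{proof}
Let $e_0,\dots,e_m$ be orthonormal eigenvectors of $\Ric$, with eigenvalues $\mu=r_0\leq r_m\leq\dots\leq r_1$. Let $\bar r$ be the mean of $r_1,\dots,r_m$, and set $d_i=r_i-\bar r$ for $i\geq1$ and $d=d_1\geq0$. Let $W$ be the Weyl tensor, $W(\sigma)$ its sectional curvature on a plane $\sigma$, and $\omega=\max_\sigma(-W(\sigma))$. Since $W$ is trace-free, $\omega\geq0$ and $|W|\leq C\omega$.

Put $D=d+\omega$, so that $|d_i|+|W|\leq CD$. As we are on a neck, we may assume $D+|\mu|\leq\eta R$. It suffices to prove that
\begin{equation*}
\Phi:=r_1-\frac Rm+2\omega=d+2\omega-\frac\mu m\leq0.
\end{equation*}
Note that $\Phi$ is the maximum, over unit vectors $e$ and planes $\sigma$, of the linear functionals $L(\Rm)=\Ric(e,e)-R/m-2W(\sigma)$. Take $e=e_1$ and a plane $\sigma$ that realize this maximum.

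We denote by a dot the result of applying $\partial_t-\Delta$ in Uhlenbeck's moving frame, and write $\mathcal E$ for any term bounded by $C\big(D^2+D|\mu|+|\mu|^3/R\big)$. First,
\begin{equation}\label{eq:Rdot}
\dot R=2|\Ric|^2=2m\bar r^2+2\mu^2+O(D^2).
\end{equation}
Next, the coordinate planes containing $e_1$ have curvature
\begin{equation*}
\sec_{1j}=W_{1j}+\frac{r_1+r_j}{m-1}-\frac{R}{m(m-1)},\qquad W_{1j}=W(e_1\wedge e_j).
\end{equation*}
Thus $\sec_{10}=W_{10}+\frac d{m-1}+\frac\mu m$, and $\sec_{1j}=\frac{\bar r}{m-1}+O(D+|\mu|)$ for $j\geq2$. Using $\sum_{j\neq1}\sec_{1j}=r_1$ and $\sum_{j\geq2}d_j=-d$, we find
\begin{align}
\dot\Ric(e_1,e_1)&=2\sum_{j\neq1}\sec_{1j}r_j
=2\bar rr_1+2(\mu-\bar r)\sec_{10}+2\sum_{j\geq2}\sec_{1j}d_j\notag\\
&=2\bar r^2+\frac{2\mu^2}m+2\bar r\Big(d-\frac\mu m\Big)-\frac{4\bar rd}{m-1}-2\bar rW_{10}+\mathcal E.\label{eq:Ricdot}
\end{align}

By the evolution equation of the Weyl tensor \cite{CM}, $\dot W$ is $O(|W|^2)$ plus the Weyl part of the operator that is diagonal in the basis $e_i\wedge e_j$ with entries $2r_ir_j/(m-1)$. This Weyl part does not change if we subtract $\bar r$ from every $r_i$. Hence $-\dot W=\frac{2\bar r}{m-1}A_W+\mathcal E$, where $A$ is diagonal with entries $A_{0i}=d_i$ and $A_{ij}=0$ for $i,j\geq1$, and $A_W$ is its Weyl part. The operator $A_W$ is diagonal, with entries
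\begin{equation*}
(A_W)_{0i}=\frac{m-2}{m-1}\,d_i,\qquad (A_W)_{ij}=-\frac{d_i+d_j}{m-1}=\frac1{m-1}\sum_{l\neq0,i,j}d_l.
\end{equation*}
All of these are at most $\frac{m-2}{m-1}d$, so
\begin{equation}\label{eq:Wdot}
-\dot W(\sigma)\leq\frac{2(m-2)}{(m-1)^2}\,\bar rd+\mathcal E.
\end{equation}
Combining \eqref{eq:Rdot}, \eqref{eq:Ricdot}, and \eqref{eq:Wdot} with $-W_{10}\leq\omega$ gives
\begin{equation*}
L(\dot\Rm)\leq2\bar r\Phi-\frac{4\bar rd}{(m-1)^2}-2\bar r\omega+\mathcal E.
\end{equation*}
Since $R=m\bar r+\mu$, equation \eqref{eq:Rdot} also gives $\Phi\dot R/R=2\bar r\Phi+2\mu^2/m^2+\mathcal E$. Therefore
\begin{equation}\label{eq:Phidot}
L(\dot\Rm)-\frac\Phi R\,\dot R\leq-\frac{4\bar rd}{(m-1)^2}-2\bar r\omega-\frac{2\mu^2}{m^2}+C\eta\,(RD+\mu^2).
\end{equation}
For $\eta$ small, the right-hand side is negative unless $D=\mu=0$. In particular, it is negative wherever $\Phi>0$.

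Suppose that $\psi=\sup\Phi/R$, which is finite, is positive. Choose points of spacetime at which $\Phi/R\to\psi$, and rescale so that $R=1$ at each of them. By \eqref{eq:neck}, the curvature bound on the surrounding neck holds at all earlier times as well. We obtain a smooth local limit flow on a backward parabolic neighborhood, in which $D+|\mu|\leq\eta R$ and $\Phi/R$ attains its maximum $\psi$ at the center. Extend the maximizing $e$ and $\sigma$ from the center by parallel transport. Then $L(\Rm)-\psi R$ is nonpositive and vanishes at the center, so $L(\dot\Rm)-\psi\dot R\geq0$ there. This contradicts \eqref{eq:Phidot}.
\end{proof}

We say that a flow \emph{has $(K,\eps)$-necks} on a time interval if, at each time in it, every point with $|\Rm|\geq K$ is an $\eps$-neck point. Given a flow with $(K,2\eps)$-necks on $[0,t')$, choose $K'=C(n)K$ so that $R\geq K'$ implies $|\Rm|\geq K$, and define
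\begin{equation*}
w=\frac1{\max\{R,K'\}}.
\end{equation*}
By \eqref{eq:neck}, this locally Lipschitz function satisfies
\begin{equation}\label{eq:w}
|\Rm|\leq\frac Cw,\qquad\big|\nabla\sqrt w\big|\leq\eta,\qquad0\leq-\partial_tw\leq\frac3m.
\end{equation}
Moreover, $-\partial_tw\geq1/m$ wherever $w<1/K'$. As $w$ stays positive until time $t'$, it follows that
\begin{equation}\label{eq:typeI}
w(p,t)\geq\min\Big\{\frac1{K'},\frac{t'-t}m\Big\}.
\end{equation}

\begin{lemma}\label{lem:separate}
Consider a flow on $S^n$ with $(K,2\eps)$-necks. Suppose that $w(p,t)<1/K'$, and let $\Sigma$ be the central sphere of a neck at $(p,t)$. Then each of the two components of $S^n\setminus\Sigma$ contains a point $q$ with $w(q,t)=1/K'$.
\end{lemma}

\begin{proof}
We work at time $t$. Let $V$ be a component, and let $q\in\overline V$ be a point farthest from $p$, at distance $r$. Since $V$ contains half of the neck, $\sqrt{w(p)}\leq4\eps r$, and in particular $q\in V$. By \eqref{eq:w}, we have $\sqrt{w(q)}\leq(4\eps+\eta)r$.

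Suppose that $w(q)<1/K'$. Then $q$ is a neck point, with central sphere $\Sigma'$, and both $\diam\Sigma$ and $\diam\Sigma'$ are much smaller than $r$. The sphere $\Sigma'$ separates $S^n$. Move from $q$ along its neck, into the side not containing $p$, to a point $q'$ at distance $2\diam\Sigma'$ from $\Sigma'$. This short path misses $\Sigma$, so $q'\in V$. Every path from $p$ to $q'$ crosses $\Sigma'$, so $\operatorname{dist}(p,q')\geq r+\diam\Sigma'$. This contradicts the choice of $q$.
\end{proof}

\begin{proposition}\label{prop:blowup}
Let $\g_i(t)$, $0\leq t\leq t_i$, be Ricci flows on $S^n$ with $(K,2\eps)$-necks, for a fixed $K$. If $\inf t_i>0$ and $|\Rm|(p_i,t_i)\to\infty$, then $\big(S^n,R(p_i,t_i)\g_i(t_i),p_i\big)$ converges smoothly to the round cylinder.
\end{proposition}

\begin{proof}
Rescale parabolically by $R(p_i,t_i)$ and shift $t_i$ to $0$. The constant $K'$ is replaced by $K_i'\to0$. By \eqref{eq:w} and \eqref{eq:typeI},
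\begin{equation*}
|\Rm|\leq C\max\{K_i',m/|t|\},\qquad1\leq w(p_i,t)\leq1+3|t|/m.
\end{equation*}
Since $\sqrt w$ is $\eta$-Lipschitz, at each fixed time all points within a given distance of $p_i$ are $2\eps$-neck points for large $i$. This also bounds the injectivity radius at $p_i$. Hence a subsequence converges to a complete flow on $(-\infty,0)$, all of whose points are $4\eps$-neck points. By Lemma~\ref{lem:pinch}, the limit has $\Ric\geq0$.

Fix $t<0$. By Lemma~\ref{lem:separate}, there are points with $w=1/K_i'\to\infty$ on both sides of the central sphere at $p_i$. By \eqref{eq:w}, their distances from $p_i$ tend to infinity. A minimizing geodesic between them crosses the central sphere, so the limit contains a line at time $t$. By the Cheeger--Gromoll theorem and Lemma~\ref{lem:pinch}, the limit is the product of $\R$ with a positively curved space form. This space form is $S^m$, because the product contains a neck.

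So the limit is a shrinking round cylinder, and its scalar curvature tends to $1$ as $t\nearrow0$. At a fixed time $t<0$ close to $0$, the function $w$ is thus close to $1$ on any given ball around $p_i$, for large $i$. By \eqref{eq:w}, the curvature on this ball stays bounded up to time $0$. The smooth convergence therefore extends to $t=0$. As this applies to every subsequence, the proof is complete.
\end{proof}

\begin{proposition}\label{prop:neckpinch}
A Ricci flow on $S^n$ with singular time $T<\infty$ and with $(K,2\eps)$-necks on $[0,T)$ develops a neckpinch. The functions $w(\cdot,t)$ converge uniformly to a continuous function $w_T$, and the complement of the regular set is $Z=\{w_T=0\}$. If $Z$ is the union of $k$ disjoint nonempty compact sets, then the regular set has more than $k$ components.
\end{proposition}

\begin{proof}
Property (i) follows from \eqref{eq:w} and \eqref{eq:typeI}, and (ii) from Proposition~\ref{prop:blowup}. The convergence of $w$ and the description of $Z$ follow from \eqref{eq:w}. Since $T$ is singular, $Z\neq\emptyset$. It remains to prove the last statement, whose case $k=1$ is (iii).

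Write $Z=Z_1\sqcup\dots\sqcup Z_k$, and let $p\in Z_j$. For times $t_i\nearrow T$, let $\Sigma_i$ be central spheres at $(p,t_i)$, and let $q_i^\pm$ be points on opposite sides of $\Sigma_i$ given by Lemma~\ref{lem:separate}. After passing to a subsequence, $q_i^\pm\to q^\pm$, and $\Sigma_i$ converges to a compact connected set $\Sigma\ni p$ in the Hausdorff topology of a fixed metric.

As $w(\cdot,t_i)\to0$ uniformly on $\Sigma_i$, we have $\Sigma\subset Z$, and hence $\Sigma\subset Z_j$. On the other hand, $w_T(q^\pm)=1/K'$, so $q^\pm\notin Z$. A path from $q^-$ to $q^+$ that misses $\Sigma$ would give a path from $q_i^-$ to $q_i^+$ that misses $\Sigma_i$, for large $i$. Thus each $Z_j$ separates $S^n$. By Alexander duality,
\begin{equation*}
\widetilde H_0(S^n\setminus Z;\R)\cong\check H^{n-1}(Z;\R)\cong\bigoplus_j\widetilde H_0(S^n\setminus Z_j;\R)
\end{equation*}
has dimension at least $k$.
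\end{proof}

\subsection{Flow of the examples}
We now return to the metrics of Section~\ref{sec:examples}.

\begin{proposition}\label{prop:main}
There exist $K>0$ and an integer $\nu$ with the following property. Let $\lambda\geq\nu$ and $s\in\Pi$, and let $\g$ be a metric on $S^n$ with $\|\g-\g_{\lambda,s}\|_{C^\nu}<1/\nu$, the norm being that of $\g_{\lambda,s}$. Then the Ricci flow of $\g$ has a singular time $T<t_*$, has $(K,\eps)$-necks on $[0,T)$, and satisfies
\begin{equation}\label{eq:where}
Z\subset\bigcup_{j\,:\,s_j>0}\{x/\lambda\in I_j\}.
\end{equation}
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:times}(b) and \eqref{eq:long}, the flows of the two caps exist beyond $t_*$. Choose $K$ so large that:
\begin{itemize}
\item all models initially have $|\Rm|<K/2$;
\item the caps have $|\Rm|<K/2$ on $[0,t_*]$;
\item in the flow of any model $N(B_s(c),c)\times\R$, every point with $|\Rm|\geq K$ is an $\eps/2$-neck point.
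\end{itemize}
The last condition can be met because the cross-sections form a compact family with $\Rm>0$.

Suppose the proposition fails for this $K$ and every $\nu$. We obtain $\lambda_i\to\infty$, $s_i\to s$, and counterexamples $\g_i(t)$, $0\leq t<T_i$. For any choice of base points, a subsequence of $\g_i(0)$ converges to a model as in Proposition~\ref{prop:metrics}(b), and Lemma~\ref{lem:local} applies to the flow of this model. We show that all three conclusions hold for large $i$, passing to subsequences without comment.

\smallskip
\emph{Step 1. The flow $\g_i(t)$ has $(K,\eps)$-necks on $[0,t_*]\cap[0,T_i)$.}
Otherwise, let $t_i'$ be the infimum of the times at which this fails. The initial curvature is less than $K/2$ for large $i$, so $t_i'$ is bounded away from $0$. By smoothness, $\g_i(t)$ has $(2K,2\eps)$-necks until slightly after $t_i'$. We can therefore choose $t_i\leq t_*$ and a point $p_i$ such that the flow has $(2K,2\eps)$-necks on $[0,t_i]$, while $|\Rm|(p_i,t_i)\geq K$ and $(p_i,t_i)$ is not an $\eps$-neck point.

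By Proposition~\ref{prop:blowup}, the sequence $|\Rm|(p_i,t_i)$ is bounded. Since $w$ does not increase in time, $|\Rm|(p_i,t)$ is then bounded uniformly for $t\leq t_i$. Let $t_i\to t_\infty$, and let $(M,p)$ be the limit model of the initial metrics based at $p_i$.

We claim that the flow of $M$ exists beyond $t_\infty$. This is clear for a cap. If $M=N\times\R$ and $N$ has extinction time $\tau\leq t_\infty$, then $R(p_i,t)\to R(p,t)$ for each $t<\tau$, by Lemma~\ref{lem:local}. As $R(p,t)\to\infty$ when $t\nearrow\tau$, this contradicts the uniform bound.

Lemma~\ref{lem:local} now shows that $(S^n,\g_i(t_i),p_i)$ converges to the flow of $M$ at time $t_\infty$. In particular, $|\Rm|(p,t_\infty)\geq K$. By the choice of $K$, the model is not a cap, and $(p,t_\infty)$ is an $\eps/2$-neck point. Hence $(p_i,t_i)$ is an $\eps$-neck point for large $i$, a contradiction.

\smallskip
\emph{Step 2. We have $T_i<t_*$.}
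Suppose that $T_i\geq t_*$. By Step 1 and \eqref{eq:typeI},
\begin{equation*}
R\leq\max\{K',m/(t_*-t)\}\quad\text{on }S^n\times[0,t_*).
\end{equation*}
By \eqref{eq:short}, there is $c\in J$ with $\tau(B_s(c),c)<t_*$, and $c\neq c_\pm$ by \eqref{eq:long}. Choose base points with $x(p_i)=\lambda_ic$. By Lemma~\ref{lem:local}, the displayed bound passes to the flow of $N(B_s(c),c)\times\R$. This is impossible, since that flow becomes extinct before $t_*$.

\smallskip
\emph{Step 3. The inclusion \eqref{eq:where} holds.}
Otherwise, there are singular points $p_i$ at which $B_{s_i}(x/\lambda_i)=B_0(x/\lambda_i)$. The limit model at $p_i$ is then a cap or a product $N(B_0(c),c)\times\R$. By \eqref{eq:long}, its flow exists beyond $t_*>T_i$. Lemma~\ref{lem:local} bounds $R(p_i,t)$ up to time $T_i$, contradicting $w_{T_i}(p_i)=0$.
\end{proof}

\subsection{Formation of neckpinches}
It only remains to make all $k$ necks pinch at the same time.

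\begin{proof}[Proof of Theorem]
Fix $\lambda\geq\nu$ so large that every $\g_{\lambda,s}$ has $\sec>0$. For a fixed $s$, the metrics $\g$ with $\sec>0$ and $\|\g-\g_{\lambda,s}\|_{C^\nu}<1/\nu$ form a nonempty open set. By Propositions~\ref{prop:main} and~\ref{prop:neckpinch}, their flows develop neckpinches. This proves the first statement.

For the second, let $T_s$, $w_s$, and $Z_s$ be the singular time, the function $w$, and the singular set of the flow of $\g_{\lambda,s}$. We claim that $T_s$ is continuous in $s$. By Lemma~\ref{lem:local}, the flow depends continuously on $s$ before the singular time, and $T_s$ is lower semicontinuous. Now let $p\in Z_{\bar s}$, and let $t<T_{\bar s}$ be close to $T_{\bar s}$. By \eqref{eq:w}, we have $w_{\bar s}(p,t)\leq3(T_{\bar s}-t)/m<1/K'$. For $s$ near $\bar s$, inequality \eqref{eq:typeI} then gives $T_s\leq t+m\,w_s(p,t)$. Hence
\begin{equation*}
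\limsup_{s\to\bar s}T_s\leq t+3(T_{\bar s}-t),
\end{equation*}
and the claim follows by letting $t\nearrow T_{\bar s}$.

Since $|\partial_tw_s|\leq3/m$, it follows that $\lim_{t\nearrow T_s}w_s(p,t)$ is continuous in $(p,s)$. The sets
\begin{equation*}
C_j=\big\{s\in\Pi:Z_s\text{ meets }\{x/\lambda\in I_j\}\big\}
\end{equation*}
are therefore closed. By \eqref{eq:where}, each $s\in\Pi$ belongs to some $C_j$ with $s_j>0$. The Knaster--Kuratowski--Mazurkiewicz lemma \cite{KKM} states that closed subsets $C_1,\dots,C_k$ of $\Pi$ with this property have a common point $s$. For this $s$, the sets $Z_s\cap\{x/\lambda\in I_j\}$ are disjoint, nonempty, and compact, and their union is $Z_s$. By Proposition~\ref{prop:neckpinch}, the regular set has more than $k$ components.
\end{proof}

\begin{proof}[Proof of Corollary]
A flow that develops a neckpinch does not shrink to a round point. Suppose that its Ricci curvature were bounded from below. Then its diameter would be bounded from above. Its volume is bounded from below, because the regular set is nonempty. By Bishop--Gromov, there would be $v>0$ such that every ball of radius $r\leq1$ has volume at least $vr^n$, at all times. The blow-up limits in (ii) would then have Euclidean volume growth, which $S^{n-1}\times\R$ does not.
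\end{proof}

\begin{remark}
The metrics $\g_{\lambda,s}$ are invariant under $\U(2)\times\mathsf O(n-4)$, so they have cohomogeneity one if $n=4$. They also come arbitrarily close to satisfying the hypothesis of \cite{H86,BW08}. Indeed, every model has $\Rm\geq0$, and has positive isotropic curvature, since the kernel of $\Rm$ is either trivial or consists of the bivectors $\frac{\partial}{\partial x}\wedge X$. By Proposition~\ref{prop:metrics}(b), given any $\beta>0$, the metrics in the Theorem can be chosen to have $\sec>0$, positive isotropic curvature, and $\Rm\geq-\beta R$, all at once.
\end{remark}

\end{document}
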